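# Counterexamples to Voiculescu's continuity and change-of-variables problems for non-microstates free entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that free Fisher information can jump along the free heat flow, and that non-microstates free entropy fails the change-of-variables formula for diagonal linear maps. Both failures occur with two variables, the smallest possible number. We also show that $\chi^*-\chi$ is unbounded on pairs of finite microstates entropy, and on polynomial automorphic images of a fixed semicircular family.

## 1. Introduction

Tuples consist of bounded self-adjoint elements of a tracial von Neumann algebra. We write $E_{\mathcal P}$ for the conditional expectation onto a von Neumann subalgebra $\mathcal P$. The conjugate variables of $Z=(Z_1,\dots,Z_d)$ are the vectors $\xi_i(Z)\in L^2(W^*(Z))$ satisfying
$$\tau(p(Z)\xi_i)=(\tau\otimes\tau)(\partial_ip(Z))$$
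for all noncommutative polynomials $p$. Voiculescu [V98] defined $\Phi^*(Z)=\sum_i\|\xi_i\|_2^2$, with value $\infty$ if some $\xi_i$ does not exist, and
$$\chi^*(Z)=\frac d2\log(2\pi e)+\frac12\int_0^\infty\Big(\frac d{1+t}-\Phi^*(Z+\sqrt t\,S)\Big)dt .$$
Here $S$ is a standard semicircular tuple free from $Z$. Microstates free entropy [V94] is denoted by $\chi$.

We settle two problems from Voiculescu's survey [V02, §3.8].

1. Is $t\mapsto\Phi^*(Z+\sqrt t\,S)$ continuous?
2. Does $\chi^*$ satisfy the change-of-variables formula that holds for $\chi$? For an invertible real matrix $\Lambda$, this would say $\chi^*(\Lambda Z)=\chi^*(Z)+\log|\det\Lambda|$.

### Previously known results

The function in the first problem is decreasing and right continuous [V98]. It is continuous for $d=1$ (see [V02, §3.8]), and for a class of Gibbs laws with convex potential, by Dabrowski [D]. The linear formula in the second problem holds for scalar multiples of orthogonal matrices [V98].

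Biane, Capitaine and Guionnet [BCG] proved $\chi\le\chi^*$. Equality holds for $d=1$ [V98] and for suitable convex potentials [D, J18]. Recently OpenAI [O] constructed a tuple with $-\infty<\chi\le\chi^*-\frac12$, and Jekel [J26] gave a variant. Their explicit examples use $2^{64}+1$ and about $5\cdot10^{15}$ variables respectively, and [O] notes that it does not address every smaller number of variables. To my knowledge, both problems above have remained open.

### New results

**Theorem A.** For every $d\ge2$ there is a $d$-tuple $Z$ with $\Phi^*(Z)<\infty$ and $\chi(Z)>-\infty$ such that $t\mapsto\Phi^*(Z+\sqrt t\,S)$ is discontinuous at some $t>0$.

**Theorem B.** For every $d\ge2$ and $K>0$ there are $\lambda>0$ and a $d$-tuple $Z$, with $\Phi^*(Z)<\infty$ and $\chi(Z)>-\infty$, such that $Z'=(\lambda Z_1,Z_2,\dots,Z_d)$ satisfies
$$\chi^*(Z')\ge\chi^*(Z)+\log\lambda+K\qquad\text{and}\qquad-\infty<\chi(Z')\le\chi^*(Z')-K .$$

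**Theorem C.** There are $m>n$ and self-adjoint polynomials $P=(P_1,\dots,P_m)$ in $n$ variables with the following property. If $(X,X')$ is a standard semicircular $(n+m)$-tuple, then
$$\chi^*\big(X,\,X'+RP(X)\big)\ge(m-n)\log R-O(1)\qquad(R\to\infty),$$
whereas $\chi(X,X'+RP(X))=\frac{n+m}2\log(2\pi e)$ for every $R$.

The tuple in Theorem C is the large-$N$ limit of the matrix model with potential $\frac12\sum x_i^2+\frac12\sum(y_a-RP_a(x))^2$. So $\chi=\chi^*$ fails even for matrix models with polynomial potential.

### Method and credit

Charlesworth and Skoufranis [CS], building on [NSS], identify conjugate variables and their projections through cumulants whose last entry is an $L^2$ vector. We use this idea quantitatively, to bound Fisher information from above.

Lemma 1 is a variant of [O, Proposition 3.2] and a free analogue of the cumulant bound of Schramm and Wein [SW]. Lemma 2 requires no semicircular noise, which is what makes the gaps in Theorems B and C unbounded. It is in the spirit of the one-variable superconvergence theorem [BV]. The first example is modelled on tensor PCA [MR], and the second on Nisan–Wigderson designs [NW].

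## 2. Standard facts

Facts (F1)–(F4) are from [V98].

**(F1)** If $S$ is standard semicircular and free from $Z$, and $\rho_i>0$, then $V=(Z_i+\rho_iS_i)_i$ has $\xi_i(V)=\rho_i^{-1}E_{W^*(V)}S_i$.

**(F2)** If $Z$ has conjugate variables and $Z'$ is free from $Z$, then $\xi_i(Z+Z')=E_{W^*(Z+Z')}\xi_i(Z)$. Multiplying $Z_i$ by $\lambda\ne0$ divides $\xi_i$ by $\lambda$ and leaves the other conjugate variables unchanged.

**(F3)** $\Phi^*$ and $\chi^*$ are additive over free tuples.

**(F4)** For $T>0$,
$$\chi^*(Z)=\chi^*(Z+\sqrt TS)-\tfrac12\int_0^T\Phi^*(Z+\sqrt tS)\,dt,$$
$$\tfrac d2\log(2\pi eT)\le\chi^*(Z+\sqrt TS)\le\tfrac d2\log\big(2\pi e(T+\max_i\|Z_i\|^2)\big).$$

**(F5)** $\sum_i[Z_i,\xi_i(Z)]=0$ [V99]. Indeed, pairing this sum with a monomial gives a telescoping sum.

**(F6)** $\chi$ satisfies the linear change-of-variables formula [V94]. If $Z$ has matrix microstates, then $\chi(Z+\sqrt tS)>-\infty$ for $t>0$ [BB]. This applies to all tuples in matrix algebras over free group factors.

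**(F7)** Write $\kappa$ for free cumulants. If $g_1,\dots,g_r$ are nonconstant monomials in a standard semicircular family, then $\kappa(g_1,\dots,g_r)$ counts the noncrossing pairings of the letters of $g_1\cdots g_r$ that pair equal letters and connect all $r$ monomials [NS, Theorem 11.12].

### Matrix notation

We will encode long tuples in two $k\times k$ matrices. Let $\mathcal B$ be the following basis of $M_k$, orthonormal for the normalized trace:
$$\sqrt k\,e_{jj},\qquad\sqrt{k/2}\,(e_{ij}+e_{ji}),\qquad \mathrm i\sqrt{k/2}\,(e_{ij}-e_{ji})\qquad(i<j).$$
Let $(s_{\nu,b})$ be a standard semicircular family free from an algebra $\mathcal M_0$. Then
$$S_\nu=k^{-1}\sum_{b\in\mathcal B}b\otimes s_{\nu,b}\qquad(\nu=1,2)\tag{1}$$
is a standard semicircular pair free from $M_k(\mathcal M_0)$ (see [VDN]). We call the $2k^2$ summands the *components* of $S$. They are orthogonal in $L^2\oplus L^2$, and each has squared norm $k^{-2}$.

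Put
$$A=\operatorname{diag}(1,\dots,k),\qquad B=\sum_{j\ge2}(e_{1j}+e_{j1}).$$
Choose polynomials $\phi_j,\psi$ with $\phi_j(i)=\delta_{ij}$, $\psi(i)=0$ and $\psi'(i)=1$ for $1\le i\le k$. For an operator matrix $v$ with diagonal part $v^{\rm diag}$, as $\|v\|\to0$,
$$\phi_j(A+v)=e_{jj}+O(\|v\|),\qquad\psi(A+v)=v^{\rm diag}+O(\|v\|^2).\tag{2}$$
The second formula holds because the linear term multiplies $v_{ij}$ by the divided difference of $\psi$ at $i,j$, which is $\delta_{ij}$.

## 3. Two cumulant estimates

Fix a tuple $Z$. Traces and norms of polynomials are evaluated at $Z$. For a word $w=i_1\cdots i_r$, let $w^*$ be its reversal and let $Z_w$ be the list $Z_{i_1},\dots,Z_{i_r}$. On formal polynomials define $D_i=(\mathrm{id}\otimes\tau)\partial_i$ and $D_w=D_{i_1}\cdots D_{i_r}$. For a monomial $p$,
$$D_wp=\sum_{p=p_0x_{i_1}p_1\cdots x_{i_r}p_r}p_0\,\tau(p_1)\cdots\tau(p_r).$$

As in [CS], the cumulant $\kappa(Z_w,\zeta)$ is defined and continuous for $\zeta\in L^2$. Sorting noncrossing partitions by the block of the last entry gives
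$$\tau(p(Z)\zeta)=\sum_w\tau(D_wp)\,\kappa(Z_w,\zeta),\tag{3}$$
where the empty word is included. In particular, these cumulants determine $E_{W^*(Z)}\zeta$.

**Lemma 1.** Let $W$ be a tuple in $\mathcal M_0$, let $\zeta\in\mathcal M_0$, and let $S$ be standard semicircular and free from $\mathcal M_0$. For $t>0$,
$$\|E_{W^*(W+\sqrt tS)}\zeta\|_2^2\le\sum_wt^{-|w|}\,|\kappa(W_w,\zeta)|^2 .$$

*Proof.* Let $(U_v)$ be the orthonormal Wick polynomials in $S$, corresponding to the basis tensors of the full Fock space. For the tuple $S$, Wick's formula says $\tau(p(S)U_v^*)=\tau(D_vp)$. By (3) and induction on $|w|$, it follows that $\kappa(S_w,U_v^*)=\delta_{vw}$.

Assume the right side of the inequality is finite. It is then the squared norm of
$$\zeta'=\sum_vt^{-|v|/2}\kappa(W_v,\zeta)\,U_v^* .$$
Put $Z=W+\sqrt tS$. Mixed cumulants vanish, so
$$\kappa(Z_w,\zeta')=t^{|w|/2}\kappa(S_w,\zeta')=\kappa(W_w,\zeta)=\kappa(Z_w,\zeta).$$
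By (3), $\zeta$ and $\zeta'$ have the same projection onto $L^2(W^*(Z))$. ∎

For $r,r'\ge1$, let $K_{r,r'}$ be the matrix $[\kappa(Z_{v^*},Z_w)]_{|v|=r,\,|w|=r'}$.

**Lemma 2.** Suppose that $K_{1,1}=I+\Delta_{1,1}$, that $K_{2,2}=H+\Delta_{2,2}$ with $H$ positive semidefinite, and that $K_{r,r'}=\Delta_{r,r'}$ otherwise. If the operator norms satisfy
$$\sum_{r,r'\ge1}2^{r+r'}\|\Delta_{r,r'}\|\le3,$$
then $Z$ has conjugate variables, and $\|\xi_i(Z)\|_2\le2$ for every $i$.

*Proof.* For polynomials $p,p'$ we have
$$\tau(p^*p')=\overline{\tau(p)}\,\tau(p')+\sum_{v,w\ne\emptyset}\kappa(Z_{v^*},Z_w)\,\tau\big((D_vp)^*D_wp'\big).\tag{4}$$
To see this for monomials, expand the left side over noncrossing partitions. The partitions with no block meeting both $p^*$ and $p'$ give the first term. Sort the others by the outermost block meeting both. This block selects letters $v^*$ in $p^*$ and $w$ in $p'$. Its central gap contributes $\tau(p_0^*p_0')$. Its other gaps, and the two outer intervals, are partitioned separately and contribute the scalar factors in $D_v$ and $D_w$. This proves (4).

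Put $a_r(p)^2=\sum_{|w|=r}\|D_wp\|_2^2$. We prove $a_1(p)\le2\|p\|_2$ by induction on the degree of $p$. It is trivial for constants. Each $D_i$ lowers degree, so the induction hypothesis gives $a_{r+1}(p)\le2a_r(p)$ for $r\ge1$. By (4) and $H\ge0$,
$$\|p\|_2^2\ge a_1(p)^2-\sum_{r,r'}\|\Delta_{r,r'}\|\,a_r(p)a_{r'}(p)\ge a_1(p)^2\Big(1-\sum_{r,r'}2^{r+r'-2}\|\Delta_{r,r'}\|\Big)\ge\tfrac14a_1(p)^2 .$$
This completes the induction.

Hence $|(\tau\otimes\tau)(\partial_ip)|=|\tau(D_ip)|\le2\|p\|_2$, and the Riesz representation theorem gives $\xi_i$. ∎

## 4. Proof of Theorem A

We observe the linear and cubic monomials in $n$ semicircular variables through free noise. We show that the error in recovering the variables can be small or large, but cannot take certain intermediate values.

### 4.1 A gap in the recovery error

Let $k=n+2n^3$. Let $\mathcal M$ be generated by a finite standard semicircular family that includes $s_1,\dots,s_n$ and $G_1,\dots,G_k$. Let $W$ be the $k$-tuple consisting of $s_1,\dots,s_n$, followed by the real and imaginary parts of all $n^3$ monomials $s_is_js_l$. Put
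$$W(u)=W+\sqrt u\,G,\qquad T=160\,n^{3/2}.$$
The last $2n^3$ coordinates of $W(u)$ are the real and imaginary parts of $s_is_js_l+\sqrt u\,c_{ijl}$. Here each $c_{ijl}$ has the form $G_a+\mathrm iG_b$, and different triples use disjoint indices.

For a von Neumann subalgebra $\mathcal P\subset\mathcal M$, define
$$\varepsilon(\mathcal P)=\Big(\frac1n\sum_i\|s_i-E_{\mathcal P}s_i\|_2^2\Big)^{1/2}.$$

**Lemma 3.** For all contractions $x_i,y_j,z_l\in\mathcal M$ and all $a\in\mathcal M$,
$$\Big|\sum_{i,j,l}\tau(c_{ijl}z_ly_jx_i)\Big|\le80n^2,\tag{5}$$
$$\Big\|\frac1n\sum_js_jas_j-\tau(a)\Big\|_2\le4n^{-1/2}\|a\|_2 .\tag{6}$$

*Proof.* Replace the generators of $\mathcal M$ by independent $N\times N$ GUE matrices. For fixed matrix contractions, the sum in (5) is a centred complex Gaussian variable with second absolute moment at most $2n^3/N^2$. Its modulus exceeds $10n^2$ with probability at most $4e^{-12nN^2}$.

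The unit ball of $M_N^n$, with the maximum of the operator norms, has a $\frac12$-net of size at most $5^{2nN^2}$. The norm of a trilinear form is at most $8$ times its maximum modulus on three such nets. Since $5^6<e^{12}$, with probability tending to one (5) holds for all matrix contractions simultaneously.

Choose realizations that have this property, have bounded norms, and converge in moments to the generators. They define a trace-preserving embedding of $\mathcal M$ into a matrix ultraproduct. Contractions lift to sequences of contractions, so (5) follows.

For (6), identify $L^2(\mathcal M)$ with the full Fock space. Let $\ell_j,r_j$ be the left and right creation operators, and $P_\Omega$ the vacuum projection. Since $\ell_j^*r_j=r_j\ell_j^*+P_\Omega$, the map $a\mapsto\sum_js_jas_j$ equals
$$nP_\Omega+\sum_j\ell_jr_j+\sum_j\ell_j^*r_j^*+\sum_j\ell_jr_j^*+\sum_jr_j\ell_j^* .$$
Each of the four sums has norm at most $\sqrt n$. ∎

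**Proposition 4.** For all $n$ larger than an absolute constant, the following hold.

(a) $\varepsilon\big(W^*(W(T))\big)\ge\frac12$.

(b) If $0\le u\le T$ and every coordinate of $W(u)$ is within $L^2$-distance $1/n$ of $\mathcal P$, then $\varepsilon(\mathcal P)\notin[\frac1{200},\frac1{50}]$.

*Proof.* (a) Apply Lemma 1 with $\zeta=s_i$. For any linear functional $f$,
$$|f(\operatorname{Re}g)|^2+|f(\operatorname{Im}g)|^2=\tfrac12\big(|f(g)|^2+|f(g^*)|^2\big).$$
The set of cubic monomials is closed under adjoints. So in each slot of the cumulants we may sum over the monomials of degree $1$ and $3$ instead of over the coordinates of $W$. For such monomials, (F7) gives
$$0\le\kappa(g_1,\dots,g_r,s_i)\le\tau(g_1\cdots g_rs_i)\le2\cdot8^r .$$
The sum of all these monomials is $z+z^3$, where $z=\sum_is_i$ has norm $2\sqrt n$. Thus $\|z+z^3\|\le10n^{3/2}$, and
$$\sum_i\|E_{W^*(W(T))}s_i\|_2^2\le\sum_{r\ge1}2\,(8/T)^r\,\tau\big((z+z^3)^rz\big)\le4\sqrt n .$$
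Hence $\varepsilon^2\ge1-4/\sqrt n$.

(b) Write $E=E_{\mathcal P}$. All implied constants in this part are absolute. For $y\in\mathcal M^n$ put
$$\Gamma(y)=n^{-2}\sum_{j,l}s_js_l\,y_l^*y_j^* .$$
We claim that if $y_j\in\mathcal P$ and $\|y_j\|\le32$ for all $j$, then the elements $r_i=s_i\Gamma(y)-E(s_i\Gamma(y))$ satisfy
$$\frac1n\sum_i\|r_i\|_2^2=O(n^{-1/4}).\tag{7}$$
Indeed, by hypothesis the element
$$s_i\Gamma(y)+\sqrt u\,n^{-2}\sum_{j,l}c_{ijl}\,y_l^*y_j^*$$
is within $O(1/n)$ of $\mathcal P$ in $L^2$. Pair it with $r_i$, which is orthogonal to $\mathcal P$ and has operator norm $O(1)$. Averaging over $i$ and using (5) gives
$$\frac1n\sum_i\|r_i\|_2^2\le\frac{\sqrt u}{n^3}\Big|\sum_{i,j,l}\tau(c_{ijl}y_l^*y_j^*r_i^*)\Big|+O(1/n)=O(\sqrt T/n).$$
This proves (7).

Now suppose $\varepsilon(\mathcal P)\le\frac1{50}$. Put $y_j=Es_j$, $\Gamma_0=\Gamma(y)$ and $\gamma=\tau(\Gamma_0)$. Then
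$$\|\Gamma_0\|\le16,\qquad\|\Gamma_0-\Gamma(s)\|_2\le16\,\varepsilon(\mathcal P),\qquad\tau(\Gamma(s))=1+1/n .$$
Therefore $|\gamma|\ge\frac12$.

Next put $y_j'=E(s_j\Gamma_0)$, so that $\|y'_j\|\le32$. Using (7) for $y$, and then (6) twice, we obtain in $L^2$
$$\Gamma(y')=n^{-2}\sum_{j,l}s_j(s_l\Gamma_0^*s_l)\Gamma_0^*s_j+O(n^{-1/8})=\bar\gamma^{\,2}+O(n^{-1/8}).$$
Finally, (7) for $y'$ gives $|\gamma|^2\varepsilon(\mathcal P)=O(n^{-1/8})$. So $\varepsilon(\mathcal P)<\frac1{200}$ for large $n$. ∎

### 4.2 A jump for two variables

Fix $n$ as in Proposition 4. For a large parameter $R$, put
$$Z=\big(R^2A+\operatorname{diag}(W),\ RB\big).$$
Take $S$ as in (1), and let $\mathcal M$ be generated by the $s_i$ and the $s_{\nu,b}$. Write the diagonal entries of $S_1$ as $k^{-1/2}G_j$. Put $Z(t)=Z+\sqrt tS$ and $\mathcal N_u=W^*(Z(ku))$. Below, $o(1)$ refers to $R\to\infty$ and is uniform for $u\in[u_0,T]$, where $u_0=10^{-6}$.

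We have, in operator norm,
$$\phi_j(R^{-2}Z_1(ku))=e_{jj}+o(1),\qquad R^2\psi(R^{-2}Z_1(ku))=\operatorname{diag}(W(u))+o(1)$$
by (2), and also $R^{-1}Z_2(ku)=B+o(1)$. The $e_{jj}$ and $B$ generate $M_k$. Hence all $e_{ij}$ and all $1\otimes W_j(u)$ are within $o(1)$ of $\mathcal N_u$.

A finite-dimensional C\*-algebra that is nearly contained in another C\*-algebra can be conjugated into it by a unitary close to $1$ [Dav, Lemma III.3.2]. So there is a unitary $U=1+o(1)$ in $M_k(\mathcal M)$ with $M_k\subset U\mathcal N_uU^*$. Then $U\mathcal N_uU^*=M_k(\mathcal P_u)$ for a subalgebra $\mathcal P_u\subset\mathcal M$, and
$$\|E_{\mathcal N_u}-\mathrm{id}\otimes E_{\mathcal P_u}\|_{L^2\to L^2}=o(1),\qquad \|W_j(u)-E_{\mathcal P_u}W_j(u)\|_2=o(1).\tag{8}$$

Let $\mathbf s=\operatorname{diag}(s_1,\dots,s_n,0,\dots,0)$ and define
$$h(u)=\frac{k^2u}n\,\tau\big(\xi_1(Z(ku))\,\mathbf s\big).$$
For $i\le n$ we have $\sqrt uG_i=W_i(u)-s_i$. So (F1) and (8) give
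$$h(u)=\frac1n\sum_{i\le n}\tau\big(E_{\mathcal P_u}(\sqrt uG_i)\,s_i\big)+o(1)=\varepsilon(\mathcal P_u)^2+o(1).$$

We now have three pieces of information.

- By (8), $\varepsilon(\mathcal P_{u_0})\le10^{-3}+o(1)$.
- We have $\mathcal N_T\subset M_k(\mathcal Q)$, where $\mathcal Q$ is generated by $W(T)$ and the $s_{\nu,b}$ other than $G$. The latter are free from $(s,G)$, so $E_{\mathcal Q}s_i=E_{W^*(W(T))}s_i$. By (8) and Proposition 4(a), $\varepsilon(\mathcal P_T)\ge\frac12-o(1)$.
- For large $R$, Proposition 4(b) gives $\varepsilon(\mathcal P_u)\notin[\frac1{200},\frac1{50}]$ for every $u\in[u_0,T]$.

For large $R$ it follows that $h(u_0)<10^{-4}<h(T)$, while $h$ never equals $10^{-4}$ on $[u_0,T]$. Thus $h$ is discontinuous.

For $t<t'$, realize $Z(t')$ as $Z(t)$ plus a further free semicircular increment. This does not change its joint law with $\mathbf s$. By (F2) and Pythagoras' theorem,
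$$\big|\tau(\xi_1(Z(t))\mathbf s)-\tau(\xi_1(Z(t'))\mathbf s)\big|^2\le\|\mathbf s\|_2^2\,\big(\Phi^*(Z(t))-\Phi^*(Z(t'))\big).$$
Therefore $\Phi^*(Z(t))$ is discontinuous on $[ku_0,kT]$.

Finally, append $d-2$ zero coordinates to $Z$ and add free semicircular noise of variance $t_0\in(0,ku_0)$. By (F1), (F3) and (F6), the resulting tuple proves Theorem A. ∎

## 5. Many polynomials in few variables

We now construct more than $2n$ polynomials in $n$ semicircular variables that have finite Fisher information. It stays finite when we adjoin a sufficiently noisy copy of the original variables.

Let $q$ be a large power of two, and fix distinct $\alpha_1,\dots,\alpha_{13}\in\mathbb F_q$. A *point* is an element of $\{1,\dots,13\}\times\mathbb F_q$. A *line* is an affine function $\ell:\mathbb F_q\to\mathbb F_q$, and it contains the points $(i,\ell(\alpha_i))$. There are $q^2$ lines, each point lies on $q$ of them, and distinct lines share at most one point.

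Put $n=13q$, $m=32q$ and $L=q/32$, so that $m>2n$. Partition the lines into classes $\mathcal L_1,\dots,\mathcal L_m$, each consisting of $L$ lines of equal slope. Lines in one class are disjoint. Let $X$ be a standard semicircular $n$-tuple indexed by the points, and define
$$g_\ell=X_{1,\ell(\alpha_1)}\cdots X_{13,\ell(\alpha_{13})},\qquad Y_a=P_a(X)=\frac1{\sqrt{2L}}\sum_{\ell\in\mathcal L_a}(g_\ell+g_\ell^*).$$

**Proposition 5.** Let $q$ be sufficiently large, let $0\le\delta\le q^{-2}$, and let $G$ be a standard semicircular $n$-tuple free from $X$. Then $(Y,\delta X+G)$ has conjugate variables, each of $L^2$-norm at most $2$.

*Proof.* We verify the hypothesis of Lemma 2. The tuple $G$ contributes only an identity block to the covariance, so we study the cumulants of $(Y,\delta X)$. Consider those with $V$ entries from $Y$ and $J$ entries from $\delta X$, and put $N=V+J$. The letter $C$ denotes absolute constants.

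*Step 1: a general bound for $V\ge1$.* A *diagram* $\pi$ consists of:

- a choice of which entries come from $Y$;
- a choice of $g$ or $g^*$ at each such entry;
- a noncrossing pairing of the resulting $13V+J$ letter positions that connects all entries.

There are at most $C^N$ diagrams. A *labelling* of $\pi$ assigns a line to each $Y$-entry and a point to each $X$-entry, so that paired letters agree. It determines an index word $w$ by replacing each line with its class. Let $\mu_\pi(w)$ count the labellings with index word $w$. By (F7), the cumulant indexed by $w$ is
$$\kappa(w)=(2L)^{-V/2}\delta^J\sum_\pi\mu_\pi(w).\tag{9}$$

Fix a diagram that has a labelling. No pair lies inside one entry, since the letters of $g_\ell$ are distinct. By connectedness, each $X$-entry is paired with a $Y$-entry. Join two $Y$-entries by an edge if some pair connects them. This simple graph is connected. It is outerplanar because the pairing is noncrossing, so it has at most $2V$ edges.

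Lines in one class are disjoint. So once $w$ is given, the line at one entry determines the whole labelling, and
$$\mu_\pi(w)\le L.\tag{10}$$

Two entries connected by at least two pairs must carry the same line. Call the classes of the equivalence relation so generated on the $Y$-entries *clusters*. Suppose there are $c$ clusters, of which $c_1$ are singletons. The thirteen letters of a singleton are paired with thirteen different entries, so counting degrees gives $13c_1\le4V+J$. Hence
$$c\le\frac{V+c_1}2\le\frac{17V+J}{26}.$$
Label the clusters along a spanning tree. There are $q^2$ choices for the first line. There are at most $q$ for each later line, since it must contain a prescribed point. Thus $\sum_w\mu_\pi(w)\le q^{c+1}$.

Combining this with (9), (10) and the Cauchy–Schwarz inequality over diagrams, we get
$$\sum_w|\kappa(w)|^2\le C^NL^{1-V}\delta^{2J}q^{1+(17V+J)/26}\le C^Nq^{\,2-9V/26+J/26-4J}.$$
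It follows that
$$\sum_w|\kappa(w)|^2\le C^Nq^{-N/78}\qquad\text{if }J\ge1\text{ or }V\ge6.\tag{11}$$

*Step 2: the remaining cumulants.* For $V=0$, the only contribution is the covariance $\delta^2I$. For $J=0$, the odd cumulants vanish. The $g_\ell$ and $g_\ell^*$ correspond to distinct basis tensors in Fock space, so $Y$ has covariance $I$. It remains to treat $V=4$, $J=0$.

Let $f_a$ be the tensor of degree $13$ corresponding to $Y_a$. The vector $Y_aY_b$ has component $f_a\otimes f_b$ in degree $26$ and component $\delta_{ab}$ in degree $0$. Therefore
$$\kappa(Y_b,Y_a,Y_{a'},Y_{b'})=\tau\big((Y_aY_b)^*Y_{a'}Y_{b'}\big)-\delta_{aa'}\delta_{bb'}-\delta_{ab}\delta_{a'b'}$$
is the Gram matrix of the components in degrees $1$ to $25$. So this part of $K_{2,2}$ is positive semidefinite, and we take it as $H$.

When $V=4$ and $J=0$, an entry has at most three neighbours, so there are no singleton clusters. The four indices of a nonzero cumulant are thus equal in pairs. By (9) and (10), the cumulant is at most $C/L$. The corresponding part of $K_{1,3}$ has at most one nonzero entry in each column and at most $3m$ in each row. Its norm is therefore at most $C\sqrt m/L=O(q^{-1/2})$. The same holds for $K_{3,1}$.

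*Step 3: summation.* For the terms covered by (11), bound the operator norm by the Hilbert–Schmidt norm. Altogether,
$$\sum_{r,r'}2^{r+r'}\|\Delta_{r,r'}\|\le4\delta^2+O(q^{-1/2})+\sum_{N\ge2}C^Nq^{-N/156}.$$
This tends to zero as $q\to\infty$, so Lemma 2 applies. ∎

Fix such a $q$ from now on. Implied constants may depend on it. By (F2), Proposition 5 has the following consequence.

**Corollary 6.** Let $(G,G')$ be standard semicircular and free from $X$. If $\rho\ge q^2$ and $R,\rho'>0$, then the last $m$ conjugate variables of $(X+\rho G,\ RY+\rho'G')$ have $L^2$-norm at most $2/R$.

### Proof of Theorem C

Let $Z=(X,X'+RY)$. The map $(x,x')\mapsto(x,x'+RP(x))$ preserves Lebesgue measure on matrix tuples and has a polynomial inverse. So it preserves $\chi$, which gives the stated value of $\chi(Z)$.

We first check that $\Phi^*(Z)=O(R^2)$. For a polynomial $p$, write $\partial_iP_a=\sum b\otimes b'$. The chain rule and the conjugate relations for $(X,X')$ give $\xi_{n+a}(Z)=X'_a$ and, for $i\le n$,
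$$(\tau\otimes\tau)(\partial_ip(Z))=\tau(X_i\,p(Z))-R\sum_a\sum\tau\big(X_a'\,b(X)\,p(Z)\,b'(X)\big).$$
The right side is $O(R)\|p(Z)\|_2$, as required.

The tuple $Z+\sqrt tS$ has the law of $(X+\sqrt tG,\ RY+\sqrt{1+t}\,G')$. By (F1), (F2) and Corollary 6,
$$\Phi^*(Z+\sqrt tS)\le\begin{cases}O(R^2),&t\le R^{-2},\\ n/t+m,&R^{-2}\le t\le q^4,\\ n/t+4m/R^2,&t\ge q^4.\end{cases}$$
Hence $\frac12\int_0^{R^2}\Phi^*(Z+\sqrt tS)\,dt\le2n\log R+O(1)$. By (F4),
$$\chi^*(Z)\ge(n+m)\log R-2n\log R-O(1).\qquad∎$$

## 6. Proof of Theorem B

Keep $X,Y,n,m$ from Section 5, and take the matrix size $k=m$. Put
$$\mathbf X=\operatorname{diag}(X_1,\dots,X_n,0,\dots,0),\qquad\mathbf Y=\operatorname{diag}(Y_1,\dots,Y_m).$$
Let $S^0$ be a standard semicircular pair free from $M_k(W^*(X))$, and define
$$Z=\big(R^5A+R^2\mathbf X+S_1^0,\ \ R^2B+R\mathbf Y+S^0_2\big),\qquad Z'=(R^{-2}Z_1,Z_2).$$
As the noise decreases, $Z$ reveals $X$ before $Y$, whereas $Z'$ reveals $Y$ before $X$. We will prove
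$$\liminf_{R\to\infty}\frac{\chi^*(Z')-\chi^*(Z)+2\log R}{\log R}\ge\frac{m-2n}{k^2}>0.\tag{12}$$

For $t=R^{2\sigma}$, put
$$F(\sigma)=t\,\Phi^*(Z+\sqrt tS),\qquad\widetilde F(\sigma)=t\,\Phi^*(Z'+\sqrt tS).$$
By (F1), both functions take values in $[0,2]$, and $\Phi^*(Z'+\sqrt tS)\le R^4+1$ for all $t$. Applying (F4) with $T=R^{10}$ and $T=R^6$ respectively gives
$$\frac{\chi^*(Z)}{\log R}\le10-\int_0^5F\,d\sigma+o(1),\qquad\frac{\chi^*(Z')}{\log R}\ge6-\int_{-2}^3\widetilde F\,d\sigma-o(1).\tag{13}$$
In the next two lemmas, $\sigma$ is fixed, $R\to\infty$, and $S$ is realized as in (1).

**Lemma 7.**
$$\liminf k^2F(\sigma)\ge\begin{cases}k^2+k,&2<\sigma<5,\\ k^2+1-n,&0<\sigma<2.\end{cases}$$

*Proof.* Put $\rho=\sqrt{1+t}\sim R^\sigma$. The pair $Z+\sqrt tS$ has the law of
$$V_1=R^5A+R^2\mathbf X+\rho S_1,\qquad V_2=R^2B+R\mathbf Y+\rho S_2 .$$
Let $\mathcal N=W^*(V)$. By (F1), $F(\sigma)=\sum_\nu\|E_{\mathcal N}S_\nu\|_2^2+o(1)$.

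Call a fixed element *recoverable* if its operator-norm distance to $\mathcal N$ tends to zero. Recoverable elements form a $*$-algebra. Suppose that the pair $\Pi S$ formed from $N$ of the components of $S$ is recoverable. Then
$$\|E_{\mathcal N}S\|_2\,\|\Pi S\|_2\ge\langle S,E_{\mathcal N}\Pi S\rangle\longrightarrow\|\Pi S\|_2^2=N/k^2,$$
so $\liminf k^2F(\sigma)\ge N$.

Write $R^{-5}V_1=A+v$. If $2<\sigma<5$, then $\|v\|=O(R^{\sigma-5})$, and (2) gives
$$R^5\rho^{-1}\psi(R^{-5}V_1)=S_1^{\rm diag}+o(1).$$
Also $\rho^{-1}V_2=S_2+o(1)$. This accounts for $k+k^2$ components.

Now let $0<\sigma<2$. Then $\|v\|=O(R^{-3})$ and $\|V_2\|=O(R^2)$. By (2), each $e_{jj}$ is within $O(R^{-3})$ of $\mathcal N$, and the elements
$$R^2\mathbf X+\rho S_1^{\rm diag}\qquad\text{and}\qquad e_{ii}V_2e_{jj}$$
are within $O(R^{-1})$ of $\mathcal N$. For $j\ge2$ put $c_j=(S_2)_{1j}$ and
$$b_j=R^{-2}e_{11}V_2e_{jj}=e_{1j}\otimes(1+\rho R^{-2}c_j).$$
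It follows that $\mathbf X$ and all matrix units are within $O(\rho R^{-2})$ of $\mathcal N$. The same holds for $e_{jj}\mathbf Y$, which is a fixed polynomial in these elements. The following elements are therefore recoverable.

- $e_{jj}S_1e_{jj}=\rho^{-1}e_{jj}(R^2\mathbf X+\rho S_1^{\rm diag})$, for $j>n$.
- $e_{ii}S_2e_{jj}=\rho^{-1}e_{ii}V_2e_{jj}$, for distinct $i,j\ge2$.
- $e_{jj}S_2e_{jj}=\rho^{-1}(e_{jj}V_2e_{jj}-Re_{jj}\mathbf Y)$, for every $j$.
- $e_{11}\otimes(c_j+c_j^*)=R^2\rho^{-1}(b_jb_j^*-e_{11})+o(1)$, for $j\ge2$. Hence $(e_{1j}+e_{j1})\otimes\operatorname{Re}c_j$ is recoverable too.

These account for $k-n$ components of $S_1$ and $k^2-(k-1)$ components of $S_2$. ∎

**Lemma 8.**
$$\limsup k^2\widetilde F(\sigma)\le\begin{cases}k^2+k,&2<\sigma<3,\\ k^2+1,&1<\sigma<2,\\ k^2+1-m,&0<\sigma<1,\\ k,&-2<\sigma<0.\end{cases}$$

*Proof.* Put $\rho_1=\sqrt{t+R^{-4}}$ and $\rho_2=\sqrt{t+1}$. The pair $Z'+\sqrt tS$ has the law of
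$$V_1=R^3A+\mathbf X+\rho_1S_1,\qquad V_2=R^2B+R\mathbf Y+\rho_2S_2 .$$
Let $\eta_\nu=\sqrt t\,\xi_\nu(V)=(\sqrt t/\rho_\nu)E_{W^*(V)}S_\nu$. Then $\|\eta_\nu\|_2\le1$ and
$$\widetilde F(\sigma)=\|\eta\|_2^2\le\langle\eta,S\rangle .$$
Call a component of $S$ *negligible* if its inner product with $\eta$ tends to zero. If all but $N$ components are negligible, then $\|\eta\|_2^2\le\|\eta\|_2\sqrt N/k+o(1)$. In that case $\limsup k^2\widetilde F(\sigma)\le N$.

By (F5),
$$[V_1,\eta_1]+[V_2,\eta_2]=0.\tag{14}$$

*The range $\sigma<3$.* Dividing (14) by $R^3$ gives $[A,\eta_1]\to0$ in $L^2$. So all off-diagonal components of $S_1$ are negligible. This leaves $k^2+k$ components.

*The range $\sigma<0$.* In addition $\|\eta_2\|_2\le\sqrt t\to0$. This leaves $k$ components.

*The range $0<\sigma<2$.* The diagonal of $[A,\eta_1]$ is zero. Taking the diagonal of (14) and dividing by $R^2$ gives
$$[B,\eta_2]_{jj}=(\eta_2)_{1j}-(\eta_2)_{j1}\longrightarrow0\qquad(j\ge2).$$
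So the $k-1$ components of $S_2$ along $\mathrm i(e_{1j}-e_{j1})$ are negligible. This leaves $k^2+1$ components.

*The range $0<\sigma<1$.* Write the first $n$ diagonal entries of $S_1$ as $k^{-1/2}G$, and the diagonal entries of $S_2$ as $k^{-1/2}G'$. Let $\mathcal Q_0$ be generated by
$$\big(X+\rho_1k^{-1/2}G,\ \ RY+\rho_2k^{-1/2}G'\big).$$
Let $\mathcal Q$ be generated by $\mathcal Q_0$ and the remaining $s_{\nu,b}$, which are free from $(X,G,G')$. Then $W^*(V)\subset M_k(\mathcal Q)$ and $E_{\mathcal Q}G_a'=E_{\mathcal Q_0}G_a'$. Since $\rho_1\to\infty$, Corollary 6 and (F1) give, for large $R$,
$$\|E_{\mathcal Q}G'_a\|_2\le\rho_2k^{-1/2}\cdot\frac2R\longrightarrow0 .$$
The entries of $\eta$ lie in $L^2(\mathcal Q)$, so the $m$ diagonal components of $S_2$ are negligible as well. This leaves $k^2+1-m$ components. ∎

By Fatou's lemma and Lemmas 7 and 8,
$$\liminf\,k^2\!\int_0^5F\,d\sigma\ge5k^2+3k+2-2n,\qquad\limsup\,k^2\!\int_{-2}^3\widetilde F\,d\sigma\le3k^2+3k+2-m .$$
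Substituting these bounds in (13) proves (12).

For $d>2$, append $d-2$ free standard semicircular variables to both pairs. By (F3), this preserves (12). By (F1) and (F6), $\Phi^*(Z)<\infty$ and $\chi(Z)>-\infty$.

Given $K$, take $R$ large and $\lambda=R^{-2}$. Then (12) gives $\chi^*(Z')\ge\chi^*(Z)+\log\lambda+K$. Finally, (F6) and $\chi\le\chi^*$ give
$$-\infty<\chi(Z')=\chi(Z)+\log\lambda\le\chi^*(Z)+\log\lambda\le\chi^*(Z')-K .\qquad∎$$
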